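\documentclass[journal]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}{Construction}
\renewcommand{\theconstruction}{\Alph{construction}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eqdef}{\triangleq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{List Codes for Unordered Pools and the Tur\'an Density of $r$-Graphs on $r+1$ Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that data is stored as a set of $r$ items from a very large
universe, and that one foreign item is added to the set. The largest
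density of a code that leaves fewer than $k$ candidates for the stored
set is the Tur\'an density $\pi(H_k^r)$ of the $r$-uniform hypergraph
with $r+1$ vertices and $k$ edges. For $k=3$ it was known to lie between
$\Omega(r^{-2}\sqrt{\log r})$ and $1/r$. We determine its order of
magnitude by proving $(k-2)/(84r)\leq\pi(H_k^r)\leq(k-2)/r$ for all
$3\leq k\leq r+1$. The proof combines consecutive differences with
constant-weight integer codes on a simplex. We also treat a problem of
Frankl and F\"uredi, in which every $r+1$ vertices must span exactly $0$
or $2$ edges. Their construction has density $2^{1-r}$, and we show that
the optimal density is $r^{-1-o(1)}$.
\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{pool} of DNA strands has no order, so the data it holds
is naturally modeled as a set or a multiset
\cite{ShoHec21,LenSieWacYaa20}. Codes that protect such data against the
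loss or addition of whole items have been studied in, e.g.,
\cite{KovTan18,KreEssZab26}. Consider the simplest case: a set of $r$
items out of $n$ is stored, and one foreign item is added to it. Unique
decoding then requires a constant-weight code of Hamming distance $4$.
Such a code contains at most a fraction $1/(n-r+1)$ of all $r$-sets, and
a checksum attains $1/n$ \cite{GraSlo80}. Its redundancy therefore grows
with the universe. If the decoder may return two candidates, however,
the redundancy can be made independent of $n$, and one may ask how it
depends on $r$.

This question is a well-studied problem of extremal combinatorics. Let
$H_k^r$ be the $r$-uniform hypergraph ($r$-graph) with $r+1$ vertices
and $k$ edges, which is unique up to isomorphism. Its \emph{Tur\'an
density} $\pi(H_k^r)$ is the limit, as $n\to\infty$, of the largest edge
density of an $n$-vertex $r$-graph in which any $r+1$ vertices span
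fewer than $k$ edges. The first nontrivial case is $k=3$. Here $H_3^2$
is the triangle, and $H_3^3$ is the $3$-graph usually denoted by
$K_4^-$. A double counting argument gives $\pi(H_k^r)\leq(k-2)/r$ (see
\cite{deC83,Sid24}).

Frankl and F\"uredi \cite{FraFur84} classified the $3$-graphs in which
every four vertices span $0$ or $2$ edges. They asked how many edges an
$r$-graph may have if every $r+1$ vertices span $0$ or $2$ edges, and
gave a geometric example of density $2^{1-r}$. Gunderson and Semeraro
\cite{GunSem17} showed that for $r=4$ the optimal density is $1/4$, and
in \cite{GunSem25} they improved the lower bound on $\pi(H_3^r)$ for a
few further values of $r$.

For large $r$, the first polynomial lower bound on $\pi(H_3^r)$ is due
to Sidorenko \cite{Sid24}. He proved $\pi(H_3^r)\geq r^{-2}$, and
$\pi(H_k^r)=\Omega_k(r^{-1-1/(k-2)})$ for fixed $k$. Clemen \cite{Cle24}
then obtained $\pi(H_3^r)=\Omega(r^{-2}\sqrt{\log r})$. These are the
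best asymptotic bounds of which we are aware, and they leave the
exponent of $r$ open for every fixed $k$. They also allow $r+1$ vertices
to span a single edge. For the problem of Frankl and F\"uredi we know of
no earlier lower bound that is polynomial in $1/r$.

Our approach has a parallel in a different error model. Yehezkeally and
Schwartz \cite{YehSch20} studied reconstruction from uniform
tandem-duplications. Building on a difference transform from
\cite{JaiFarSchBru17}, they mapped the descendants of a word to $\N^m$
so that each error adds a unit vector. The problem then becomes one of
designing constant-weight codes on a simplex, for typical words only. We
take a similar view of sets: the universe is divided into $m$ parts,
and a set is mapped to the vector of its intersection sizes. Unlike the
map of \cite{YehSch20}, ours is far from injective, and two new tools
are needed. First, we multiply consecutive differences taken from all
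the parts, so that a single linear test serves every part at once.
Second, we give a checksum on the simplex that reserves more room for an
error in a large coordinate than for an error in a small one, and still
takes only $O(r)$ values.

The results are as follows. We prove that
\[
\frac{1}{42r}\leq\pi(H_3^r)\leq\frac1r\qquad\text{for all }r\geq2,
\]
and more generally that the upper bound $(k-2)/r$ is tight up to a
factor of $84$ for all $3\leq k\leq r+1$ (Theorem~\ref{th:main}). For
the problem of Frankl and F\"uredi we determine the exponent: the
optimal density is $r^{-1-o(1)}$ (Theorem~\ref{th:paired}).

Section~\ref{sec:prelim} fixes notation and recalls the upper bound.
Section~\ref{sec:tools} develops the two tools. Section~\ref{sec:density}
contains the constructions, the proofs of both theorems, and a
comparison with earlier work. Section~\ref{sec:conclusion} lists what
remains open.

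\section{Preliminaries}\label{sec:prelim}

We write $\N=\{0,1,2,\ldots\}$ and $[m]=\{1,\ldots,m\}$, and we let
$e_b\in\N^m$ be the $b$th unit vector. Empty products equal $1$. We
assume $r\geq2$ throughout. For a set $U$ and $x\in U$, we abbreviate
$U\setminus\{x\}$ to $U-x$.

Let $V$ be a set of size $n>r$. A \emph{code} is a family $C$ of
$r$-subsets of $V$, and its \emph{density} is $|C|/\binom nr$. The
\emph{list} of an $(r+1)$-set $U\subseteq V$ is
\[
C[U]\eqdef\{x\in U: U-x\in C\}.
\]

\begin{definition}
We call $C$ an \emph{$\ell$-list code} if $|C[U]|\leq\ell$ for all $U$,
and a \emph{paired code} if $|C[U]|\in\{0,2\}$ for all $U$.
\end{definition}

Removing a random element of $V$, together with the codewords containing
it, preserves both properties and preserves the density on average. The
optimal densities are therefore non-increasing in $n$ and have limits,
as in \cite{KatNemSim64}. For $\ell$-list codes with $\ell\leq r$ the
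limit is $\pi(H_{\ell+1}^r)$. For paired codes we denote it by
$\pi_0(r)$. Clearly $\pi_0(r)\leq\pi(H_3^r)$.

The upper bound is known, and we include its short proof.

\begin{lemma}[see \cite{deC83,Sid24}]\label{lem:upper}
For $2\leq\ell\leq r$ we have $\pi(H_{\ell+1}^r)\leq(\ell-1)/r$.
\end{lemma}
\begin{IEEEproof}
Let $C$ be an $\ell$-list code of density $\delta>0$. For an $(r-1)$-set
$T$, let $d(T)$ be the number of codewords containing $T$. Then
$\sum_T d(T)=r|C|$, and the average of $d(T)$ is $\delta(n-r+1)$. For
$S\in C$ and $z\notin S$, at most $\ell-1$ elements of $S$ belong to
$C[S\cup\{z\}]$. Hence
$\sum_{x\in S}(d(S-x)-1)\leq(\ell-1)(n-r)$. Summing over $S$ and using
convexity,
\begin{align*}
(\ell-1)(n-r)|C|&\geq\sum_T d(T)(d(T)-1)\\
&\geq r|C|\bigl(\delta(n-r+1)-1\bigr).
\end{align*}
The claim follows as $n\to\infty$.
\end{IEEEproof}

From here on we take $V=[m]\times[N]$, where $m$ depends only on $r$ and
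$N\to\infty$. We call $V_b\eqdef\{b\}\times[N]$ the $b$th \emph{part},
and order it by the second coordinate. The \emph{profile} of
$S\subseteq V$ is
\[
\psi(S)\eqdef\bigl(|S\cap V_1|,\ldots,|S\cap V_m|\bigr)\in\N^m .
\]
Adding an element of $V_b$ to $S$ adds $e_b$ to its profile. The
profiles of $r$-sets lie in the \emph{simplex}
\[
\Delta^{m-1}_r\eqdef\Bigl\{v\in\N^m:\sum_{b=1}^m v_b=r\Bigr\}.
\]
For $v\in\N^m$ and $j\in\N$ we write $c_j(v)\eqdef|\{b: v_b\geq j\}|$.

\begin{example}\label{ex:basic}
Keep the sets whose profile $v$ is binary and has a prescribed value of
$\sum_b bv_b\bmod m$, as in \cite{GraSlo80}. This is a $2$-list code.
However, binary profiles are rare unless $m=\Omega(r^2)$, so this
argument gives a density of order only $r^{-2}$. To reach the order
$1/r$ we shall take $m=O(r)$. A typical set then meets linearly many
parts more than once, and a checksum of the profile cannot distinguish
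between elements of the same part.
\end{example}

\section{Differences and Checksums}\label{sec:tools}

We bound the size of a list in two steps. A checksum on the simplex
confines the list to one part, and consecutive differences show that it
has at most two elements there. We begin with the second step.

\subsection{Products of consecutive differences}

Let $R$ be the polynomial ring over $\F_2$ with a variable $X_x$ for
each $x\in V$, and a further variable $X_b$ for each $b\in[m]$. The
latter are needed only for paired codes. A \emph{test} is an
$\F_2$-linear map $h:R\to\F_2$. A \emph{random test} assigns independent
uniform bits to the monomials, so $h(f)$ is a uniform bit for every
$f\neq0$.

\begin{definition}
A \emph{row} is a finite, possibly empty, sequence of distinct
variables. An \emph{array} is a finite family of rows. For an array
$\cA$ and $i\geq1$, define
\[
\phi_i(\cA)\eqdef
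\prod_{\substack{(Y_1,\ldots,Y_k)\in\cA\\ k>i}}(Y_i+Y_{i+1}).
\]
\end{definition}

Since $R$ is an integral domain, $\phi_i(\cA)\neq0$. A random test thus
takes the value $1$ on it with probability $1/2$, however many rows
$\cA$ has.

\begin{lemma}\label{lem:diff}
Fix an array $\cA$ and one of its rows, of length $k\geq1$. For
$q\in[k]$, let $\cA^q$ be obtained by deleting the $q$th entry of that
row.
\begin{enumerate}
\item If $i\geq k$, then $\phi_i(\cA^q)=\phi_i(\cA)$ for all $q$.
\item If $1\leq p<q<s\leq k$ and $i=q-1$, then
\[
\phi_i(\cA^p)+\phi_i(\cA^q)+\phi_i(\cA^s)=0 .
\]
\item Let $k\geq2$, and let $h_1,\ldots,h_J$ be tests with $J\geq k-2$.
Then the number of $q\in[k]$ such that $h_i(\phi_i(\cA^q))=1$ for all
$i\in[J]$ is $0$ or $2$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Let the row be $(Y_1,\ldots,Y_k)$, and let $G_i$ be the product of the
factors that the other rows contribute to $\phi_i(\cA)$. For $i\geq k-1$
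we have $\phi_i(\cA^q)=G_i$, and for $i\geq k$ we also have
$\phi_i(\cA)=G_i$. This proves the first claim.

For $1\leq i\leq k-2$ we have
\begin{equation}\label{eq:three}
\phi_i(\cA^q)=G_i\cdot
\begin{cases}
Y_{i+1}+Y_{i+2} & q\leq i,\\
Y_i+Y_{i+2} & q=i+1,\\
Y_i+Y_{i+1} & q\geq i+2 .
\end{cases}
\end{equation}
These three polynomials sum to zero, which proves the second claim.

For the third claim, the conditions with $i\geq k-1$ do not depend on
$q$. If one of them fails, the number in question is $0$, so assume that
they all hold. For $i\in[k-2]$ put
\[
\alpha_i=h_i\bigl(G_i(Y_i+Y_{i+1})\bigr),\quad
\beta_i=h_i\bigl(G_i(Y_{i+1}+Y_{i+2})\bigr).
\]
Let $w_j=\prod_{i\leq j}\alpha_i\prod_{j<i\leq k-2}\beta_i$ for
$0\leq j\leq k-2$, and let $w_{-1}=w_{k-1}=0$. By \eqref{eq:three}, for
every $q\in[k]$,
\[
\prod_{i=1}^{k-2}h_i(\phi_i(\cA^q))=w_{q-2}+w_{q-1}\quad\text{in }\F_2 .
\]
The left-hand side is the indicator that $q$ passes all the tests, and
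the right-hand sides sum to zero. Hence the number of such $q$ is even.
It is less than $3$, since a test cannot equal $1$ on all three
polynomials of the second claim.
\end{IEEEproof}

\subsection{A checksum on the simplex}

In this subsection $m=4r$. We shall later add to the checksum an integer
that records test outcomes. Between deletions from parts holding at most
$k$ elements, that integer will vary by less than $(k-1)!$. The checksum
must therefore leave gaps of this size, which it can afford because
large coordinates are rare.

\begin{definition}
Let $B_0=4r$, $B_1=r$, and $B_j=\lfloor 2^{2-j}r/j!\rfloor$ for
$j\geq2$. A vector $v\in\Delta^{m-1}_r$ is \emph{typical} if
$c_j(v)\leq B_j$ for all $j\in\N$.
\end{definition}

\begin{lemma}\label{lem:typical}
At least $3/4$ of the $r$-subsets of $V$ have a typical profile.
\end{lemma}
\begin{IEEEproof}
The conditions for $j\leq2$ hold for every $v\in\Delta^{m-1}_r$. Draw
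$r$ elements of $V$ uniformly without replacement. Any $j$ specified
draws all fall in a specified part with probability at most $m^{-j}$.
Thus
\[
\E[c_j]\leq m\binom rj m^{-j}\leq\frac{4^{1-j}r}{j!}.
\]
Since $c_j$ is an integer, $c_j>B_j$ implies $c_j>2^{2-j}r/j!$. By
Markov's inequality this has probability at most $2^{-j}$. Finally,
$\sum_{j\geq3}2^{-j}=1/4$.
\end{IEEEproof}

\begin{lemma}\label{lem:checksum}
There is a function $W:\N^m\to\Z$ with the following property. Let
$u\in\Delta^{m-1}_{r+1}$ and $b,b'\in[m]$ be such that $u-e_b$ and
$u-e_{b'}$ are typical, and let $k=\max\{u_b,u_{b'}\}$. Then
$(k-1)!\leq r$, and if $b\neq b'$ then
\[
(k-1)!\leq\bigl|W(u-e_b)-W(u-e_{b'})\bigr|\leq 8r .
\]
\end{lemma}
\begin{IEEEproof}
Define $A_0=0$ and, for $j\geq1$,
\[
A_j=A_{j-1}+(j-1)!\,B_{j-1}+j!\,B_{j+1}.
\]
We have
\begin{align*}
\sum_{j\geq0}j!\,B_j&\leq 4r+r+\sum_{j\geq2}2^{2-j}r=7r,\\
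\sum_{j\geq1}j!\,B_{j+1}&\leq\sum_{j\geq1}\frac{2^{1-j}r}{j+1}\leq r,
\end{align*}
so $0=A_0\leq A_1\leq\cdots\leq8r$. For $j\geq1$ and $v\in\N^m$ let
\begin{align*}
T_j&=\begin{cases}
A_{j-1}+(j-1)!+j!\,B_{j+1} & j\text{ even},\\
A_{j-1}+(j-1)!\,B_{j-1} & j\text{ odd},
\end{cases}\\
p_j(v)&=\bigl|\{(a,a'): a<a',\ v_a\geq j-1,\ v_{a'}\geq j\}\bigr|,
\end{align*}
and set
\[
W(v)\eqdef\sum_{j\geq1}\Bigl(T_j\,c_j(v)+(-1)^j(j-1)!\,p_j(v)\Bigr).
\]
The terms with $j>\max_a v_a$ vanish.

Suppose that $u-e_b$ is typical, and write $j=u_b\geq1$. In passing from
$u$ to $u-e_b$, the only statement of the form ``$u_a\geq i$'' that
changes is ``$u_b\geq j$''. It enters $c_j$, it enters $p_j$ through the
second member of a pair, and it enters $p_{j+1}$ through the first.
Therefore
\[
D(b)\eqdef W(u)-W(u-e_b)=T_j+(-1)^j\theta(b),
\]
where
\begin{align*}
\theta(b)={}&(j-1)!\,\bigl|\{a<b: u_a\geq j-1\}\bigr|\\
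&-j!\,\bigl|\{a>b: u_a\geq j+1\}\bigr| .
\end{align*}
The coordinate $b$ is itself counted by $c_{j-1}(u-e_b)$. Hence
$B_{j-1}\geq1$, which implies $(j-1)!\leq r$. For the same reason,
typicality gives
\[
-j!\,B_{j+1}\leq\theta(b)\leq(j-1)!\,(B_{j-1}-1).
\]
For either parity of $j$, the choice of $T_j$ now yields
\begin{equation}\label{eq:window}
A_{j-1}+(j-1)!\leq D(b)\leq A_j .
\end{equation}
The same statements hold for $b'$. In particular $(k-1)!\leq r$ and
$|D(b)-D(b')|\leq8r$.

It remains to prove the lower bound for $b\neq b'$. If $u_b\neq u_{b'}$,
say $k=u_b>u_{b'}$, then \eqref{eq:window} gives
$D(b')\leq A_{k-1}\leq D(b)-(k-1)!$. If $u_b=u_{b'}=k$, say with $b<b'$,
then the first count in $\theta(b')$ exceeds that in $\theta(b)$ by at
least one, and the second count is no larger. Thus
$\theta(b')-\theta(b)\geq(k-1)!$.
\end{IEEEproof}

\section{Density of List Codes}\label{sec:density}

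\subsection{Codes with bounded lists}

We keep $m=4r$. For $S\subseteq V$, let $\cA(S)$ be the array with one
row for each part $V_b$. That row lists the variables $X_x$,
$x\in S\cap V_b$, in increasing order of $x$.

\begin{construction}\label{con:a}
Fix tests $h_{i,j}$ for $0\leq j<i\leq r-1$.
\begin{itemize}
\item
Call an $r$-set $S$ \emph{admissible} if $\psi(S)$ is typical and, for
every $i\in[r-1]$, some $j<i$ satisfies $h_{i,j}(\phi_i(\cA(S)))=1$. Let
$\gamma_i(S)\in\{0,\ldots,i-1\}$ be the least such $j$.
\item
For admissible $S$, put
\[
\gamma(S)\eqdef\sum_{i=1}^{r-1}(i-1)!\,\gamma_i(S).
\]
This is an expansion in the factorial number system, so $\gamma(S)$
determines every $\gamma_i(S)$.
\item
For $\sigma\in\Z_{9r}$, let $C_\sigma$ consist of the admissible sets
$S$ with
\[
W(\psi(S))+\gamma(S)\equiv\sigma\pmod{9r}.
\]
\end{itemize}
\end{construction}

\begin{lemma}\label{lem:a}
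For every choice of the tests, each $C_\sigma$ is a $2$-list code.
\end{lemma}
\begin{IEEEproof}
Let $U$ be an $(r+1)$-set with profile $u$. Take $x,y\in C_\sigma[U]$
with $x\in V_b$ and $y\in V_{b'}$, and put $k=\max\{u_b,u_{b'}\}$. By
the first claim of Lemma~\ref{lem:diff}, for $i\geq k$ we have
\[
\phi_i(\cA(U-x))=\phi_i(\cA(U))=\phi_i(\cA(U-y)).
\]
Hence $\gamma_i(U-x)=\gamma_i(U-y)$ for $k\leq i\leq r-1$, and
\begin{equation}\label{eq:noise}
|\gamma(U-x)-\gamma(U-y)|\leq\sum_{i=1}^{k-1}(i-1)!\,(i-1)<(k-1)!\,.
\end{equation}
Moreover, $(k-1)!\leq r$ by Lemma~\ref{lem:checksum}. Since both sets
lie in $C_\sigma$, the integer
\[
W(u-e_b)-W(u-e_{b'})+\gamma(U-x)-\gamma(U-y)
\]
is divisible by $9r$. By Lemma~\ref{lem:checksum} and \eqref{eq:noise}
its absolute value is less than $9r$, so it is zero. If $b\neq b'$, this
contradicts \eqref{eq:noise} and the lower bound of
Lemma~\ref{lem:checksum}. Therefore $b=b'$, and then
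$\gamma(U-x)=\gamma(U-y)$.

Thus $C_\sigma[U]$ lies in a single part $V_b$, and every
$\gamma_i(U-x)$ is constant over $x\in C_\sigma[U]$. Suppose that the
list has three elements, in positions $p<q<s$ of $U\cap V_b$. Put
$i=q-1\in[r-1]$, and let $j$ be the common value of $\gamma_i$. Then
$h_{i,j}$ equals $1$ on three polynomials whose sum is zero, by the
second claim of Lemma~\ref{lem:diff}. This is impossible.
\end{IEEEproof}

We can now prove the main result.

\begin{theorem}\label{th:main}
For all $r\geq2$ and $3\leq k\leq r+1$,
\[
\frac{k-2}{84r}\leq\frac{1}{42r}\left\lfloor\frac{k-1}{2}\right\rfloor
\leq\pi(H_k^r)\leq\frac{k-2}{r}.
\]
In particular, $\pi(H_3^r)=\Theta(1/r)$.
\end{theorem}
\begin{IEEEproof}
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, use
independent random tests in Construction~\ref{con:a}. Every
$\phi_i(\cA(S))$ is nonzero, so a set with a typical profile is
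admissible with probability
\[
\prod_{i=1}^{r-1}(1-2^{-i})
\geq\frac{315}{1024}\Bigl(1-\sum_{i\geq5}2^{-i}\Bigr)>\frac27 ,
\]
where $315/1024=\prod_{i=1}^4(1-2^{-i})$. By Lemma~\ref{lem:typical},
some choice of the tests makes at least a fraction
$\frac34\cdot\frac27=\frac3{14}$ of all $r$-sets admissible.

The $9r$ codes $C_\sigma$ partition the admissible sets. Let
$j=\lfloor(k-1)/2\rfloor$, and take the union of the $j$ largest of
them. Its density is at least $\frac{3}{14}\cdot\frac{j}{9r}=j/(42r)$.
By Lemma~\ref{lem:a}, its lists have size at most $2j\leq k-1$. This
holds for every $N$, which proves the theorem.
\end{IEEEproof}

In coding terms, the optimal redundancy for list size two is
$\log_2 r+O(1)$ bits in the limit of a large universe.

\subsection{Paired codes}

Construction~\ref{con:a} does not give paired codes. For instance, if
the added element falls in a part that the codeword does not meet, then
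the list has size one. To avoid this, we let parts with no elements
share a row with parts that have one element. We also use a single test
for each $i$, so that the third claim of Lemma~\ref{lem:diff} applies.

In this subsection $r$ is sufficiently large, and
\[
\lambda=\sqrt{\ln r},\qquad m=\lfloor r/\lambda\rfloor,\qquad
K=\left\lceil\frac{6\ln r}{\ln\ln r}\right\rceil .
\]

\begin{definition}
Let $v\in\N^m$. A coordinate $b$ is \emph{light} if $v_b\leq1$, and
\emph{heavy} otherwise. For light $b$ put
\[
\rho_v(b)=|\{a<b: v_a\leq1\}|,\qquad g_v(b)=\lfloor\rho_v(b)/K\rfloor .
\]
The light coordinates sharing a value of $g_v$ form a \emph{block} of
$v$. We call $v$ \emph{regular} if all its entries are at most $K$, and
each of its blocks contains a coordinate $b$ with $v_b=1$.
\end{definition}

Every block has size $K$, except possibly the last one.

\begin{lemma}\label{lem:regular}
As $N\to\infty$, the fraction of $r$-subsets of $V$ with a regular
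profile has a limit, and this limit tends to $1$ as $r\to\infty$.
\end{lemma}
\begin{IEEEproof}
As $N\to\infty$, the profile of a uniform $r$-set converges in
distribution to the occupancy vector $v$ of $r$ balls thrown
independently and uniformly into $m$ bins. For large $r$, both
$er/(mK)$ and $2/\lambda$ are at most $(\ln r)^{-1/3}$, and
$(\ln r)^{-K/3}\leq r^{-2}$. Hence the probability that some entry of
$v$ exceeds $K$ is at most
\[
m\binom rK m^{-K}\leq m\Bigl(\frac{er}{mK}\Bigr)^K\leq\frac1r .
\]

Let $z_0$ and $z_1$ be the numbers of entries equal to $0$ and to $1$.
Then
\begin{align*}
\E[z_0]&=m(1-1/m)^r=r^{1-o(1)},\\
\E[z_1]&=r(1-1/m)^{r-1}\geq\lambda\,\E[z_0].
\end{align*}
Moving one ball changes each $z_i$ by at most $2$. The bounded
differences inequality \cite{McD89} therefore gives
$\Pr(|z_i-\E[z_i]|\geq\tau)\leq2\exp(-\tau^2/(2r))$. Taking
$\tau=r^{2/3}$, we get $z_0/(z_0+z_1)\leq2/\lambda$ with probability
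$1-o(1)$.

Now condition on the heavy coordinates and their values. These determine
$z_0$ and $z_1$, and we assume that the last inequality holds. By
symmetry, the zeros form a uniform $z_0$-subset of the light
coordinates. A block of size $j$ thus consists only of zeros with
probability at most $(2/\lambda)^j$. The probability that some block
does so is at most $m(2/\lambda)^K+2/\lambda=o(1)$.
\end{IEEEproof}

The next checksum identifies a heavy coordinate exactly. For a light
coordinate it identifies the block, and nothing more.

\begin{lemma}\label{lem:checksum2}
For $v\in\N^m$ define
\[
W'(v)\eqdef\sum_{b:\,v_b=0}g_v(b)+\sum_{b:\,v_b\geq2}b\,(v_b-1)
-2m\,c_2(v).
\]
Let $u\in\N^m$ and $u_b,u_{b'}\geq1$. Then
\[
W'(u-e_b)\equiv W'(u-e_{b'})\pmod{4m}
\]
if and only if $b=b'$, or $b$ and $b'$ lie in the same block of $u$.
\end{lemma}
\begin{IEEEproof}
We compute $D'(b)\eqdef W'(u-e_b)-W'(u)$ in three cases.

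If $u_b\geq3$, only the second sum changes, and $D'(b)=-b\in[-m,0)$.

If $u_b=1$, the light coordinates stay the same and $b$ joins the first
sum. Hence $D'(b)=g_u(b)\in[0,m)$.

If $u_b=2$, then $b$ becomes light, and $\rho$ increases by one at every
later light coordinate. Hence $D'(b)=2m-b+\eta(b)$, where
\[
\eta(b)=\bigl|\{a>b: u_a=0,\ K\text{ divides }\rho_u(a)+1\}\bigr| .
\]
The function $\eta$ is non-increasing, and $0\leq\eta(b)<m$. So $D'$ is
strictly decreasing on these coordinates, with values in $[m,3m)$.

The three ranges are disjoint and lie in $[-m,3m)$. Thus two values of
$D'$ are congruent modulo $4m$ exactly when they are equal, and the
claim follows.
\end{IEEEproof}

For $S\subseteq V$ with profile $v$, we define a second array $\cB(S)$.
Each heavy coordinate $b$ contributes the same row as in $\cA(S)$. Each
block of $v$ contributes the row of the variables $X_b$, in increasing
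order of $b$, where $b$ ranges over the coordinates of the block with
$v_b=1$. Every element of $S$ thus corresponds to exactly one entry of
$\cB(S)$. If the element is alone in its part, that entry records only
the part.

\begin{construction}\label{con:b}
Fix tests $h_1,\ldots,h_{K-1}$ and $\sigma\in\Z_{4m}$. Let $C$ consist
of the $r$-sets $S$ such that
\begin{itemize}
\item $\psi(S)$ is regular;
\item $W'(\psi(S))\equiv\sigma\pmod{4m}$;
\item $h_i(\phi_i(\cB(S)))=1$ for all $i\in[K-1]$.
\end{itemize}
\end{construction}

\begin{lemma}\label{lem:b}
The code $C$ of Construction~\ref{con:b} is a paired code.
\end{lemma}
\begin{IEEEproof}
Let $U$ be an $(r+1)$-set with profile $u$, and suppose that
$x\in C[U]$, with $x\in V_b$. We must show that $|C[U]|=2$. Let
$Z\subseteq U$ be the set of elements whose entries lie in the same row
of $\cB(U)$ as that of $x$, and let $k=|Z|$. By
Lemma~\ref{lem:checksum2}, $U-y$ satisfies the second condition of the
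construction if and only if $y\in Z$.

Next, $U-y$ satisfies the first condition for every $y\in Z$, and
$2\leq k\leq K+1$. Indeed, if $u_b\geq2$, then all these sets have the
regular profile $u-e_b$, and $k=u_b$. If $u_b=1$, then their profiles
have the same heavy entries, the same blocks, and the same number of
ones in each block. They are therefore all regular, since $\psi(U-x)$
is. In this case $k\leq K$, and $k\geq2$ because the block of $b$ still
contains a one in $\psi(U-x)$.

It remains to count the elements $y\in Z$ for which $U-y$ passes the
tests. If $u_b=2$, then $Z=\{x,y\}$ for some $y$, and
$\cB(U-x)=\cB(U-y)$, because the remaining element of $V_b$ is recorded
only as $X_b$. Hence $C[U]=Z$.

If $u_b\neq2$, then deleting an element of $Z$ does not change which
coordinates are light. The arrays $\cB(U-y)$, $y\in Z$, are then exactly
those obtained from $\cB(U)$ by deleting one entry of the row of $Z$.
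Since $K-1\geq k-2$, the third claim of Lemma~\ref{lem:diff} shows that
$0$ or $2$ of them pass the tests. As $\cB(U-x)$ passes, the number is
$2$.
\end{IEEEproof}

\begin{theorem}\label{th:paired}
For all sufficiently large $r$,
\[
r^{-1-5/\ln\ln r}\leq\pi_0(r)\leq r^{-1}.
\]
\end{theorem}
\begin{IEEEproof}
The upper bound follows from Lemma~\ref{lem:upper}. In
Construction~\ref{con:b}, choose independent random tests and an
independent uniform $\sigma$. A set with a regular profile then belongs
to $C$ with probability $2^{1-K}/(4m)$. By Lemmas~\ref{lem:regular}
and~\ref{lem:b}, for large $r$,
\[
\pi_0(r)\geq(1-o(1))\frac{2^{-K}}{2m}\geq\frac{2^{1-K}}{r}
\geq r^{-1-6\ln2/\ln\ln r}.
\]
Since $6\ln2<5$, the theorem follows.
\end{IEEEproof}

\subsection{Relation to earlier results}

For $k=3$, Theorem~\ref{th:main} exceeds the bound $r^{-2}$ of
\cite{Sid24} as soon as $r>42$. It improves the asymptotic bound of
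\cite{Cle24} by a factor of order $r/\sqrt{\log r}$. For fixed $k\geq4$
it improves the bound of \cite{Sid24} by a factor of order
$r^{1/(k-2)}$. It gives nothing new for the small values of $r$ treated
in \cite{FraFur84,GunSem17,GunSem25}. Nor does it for $k=r+1$, where
Pikhurko \cite{Pik25} proved the much finer estimate
$\pi(H_{r+1}^r)=1-\Theta(1/r)$.

Several ingredients have precedents. Profiles with a modular checksum, as
in Example~\ref{ex:basic}, are standard \cite{GraSlo80,KovTan18}. For an
array with a single row, the third claim of Lemma~\ref{lem:diff} yields
paired codes of density $2^{1-r}$, and is an algebraic counterpart of
the geometric constructions in \cite{FraFur84}. Linear algebra over
finite fields was used by Ellis, Ivan and Leader \cite{EllIvaLea24} to
obtain densities independent of $r$ for other forbidden hypergraphs.
Recording the first successful test imitates the familiar decomposition
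of a complete graph into bipartite graphs. Finally, the monotonicity
arguments in Lemmas~\ref{lem:checksum} and~\ref{lem:checksum2} are
modeled on Levenshtein's decoding of Varshamov--Tenengolts codes
\cite{VarTen65,Lev66}.

\section{Conclusion}\label{sec:conclusion}

Viewing an added element as a unit step on a simplex, we determined
$\pi(H_k^r)$ up to an absolute constant factor for all
$3\leq k\leq r+1$. The same method determined the exponent of $r$ in the
problem of Frankl and F\"uredi.

Some questions remain. We did not optimize the constant $42$, and we do
not know whether $r\,\pi(H_3^r)$ converges, or whether it tends to $1$.
For paired codes our bounds differ by a factor of
$r^{O(1/\log\log r)}$, so it is open whether $\pi_0(r)=\Theta(1/r)$.
Lastly, our tests are chosen at random and have long descriptions. An
application to storage would require explicit tests and an efficient
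encoder.

\begin{thebibliography}{99}

\bibitem{Cle24}
F.~C. Clemen, ``Applications of sparse hypergraph colorings,''
arXiv:2406.01499, 2024.

\bibitem{deC83}
D.~de~Caen, ``Extension of a theorem of Moon and Moser on complete
subgraphs,'' \emph{Ars Combin.}, vol.~16, pp. 5--10, 1983.

\bibitem{EllIvaLea24}
D.~Ellis, M.-R. Ivan, and I.~Leader, ``Tur\'an densities for daisies and
hypercubes,'' \emph{Bull. London Math. Soc.}, vol.~56, 2024.

\bibitem{FraFur84}
P.~Frankl and Z.~F\"uredi, ``An exact result for 3-graphs,''
\emph{Discrete Math.}, vol.~50, pp. 323--328, 1984.

\bibitem{GraSlo80}
R.~L. Graham and N.~J.~A. Sloane, ``Lower bounds for constant weight
codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~26, no.~1, pp. 37--43,
1980.

\bibitem{GunSem17}
K.~Gunderson and J.~Semeraro, ``Tournaments, 4-uniform hypergraphs and
an exact extremal result,'' \emph{J. Combin. Theory Ser. B}, vol. 126,
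pp. 114--136, 2017.

\bibitem{GunSem25}
K.~Gunderson and J.~Semeraro, ``Tur\'an numbers and switching,''
\emph{Discrete Math.}, vol. 348, 2025.

\bibitem{JaiFarSchBru17}
S.~Jain, F.~Farnoud, M.~Schwartz, and J.~Bruck, ``Duplication-correcting
codes for data storage in the DNA of living organisms,'' \emph{IEEE
Trans. Inf. Theory}, vol.~63, no.~8, pp. 4996--5010, 2017.

\bibitem{KatNemSim64}
G.~Katona, T.~Nemetz, and M.~Simonovits, ``On a problem of Tur\'an in
the theory of graphs,'' \emph{Mat. Lapok}, vol.~15, pp. 228--238, 1964.

\bibitem{KovTan18}
M.~Kova\v{c}evi\'c and V.~Y.~F. Tan, ``Codes in the space of
multisets---coding for permutation channels with impairments,''
\emph{IEEE Trans. Inf. Theory}, vol.~64, no.~7, pp. 5156--5169, 2018.

\bibitem{KreEssZab26}
A.~Kreindel, I.~B. Essayag, and A.~L. Zabokritskiy, ``Multiset deletion
codes: Cyclic syndrome constructions, bounds, and exact results,''
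arXiv:2601.05636, 2026.

\bibitem{LenSieWacYaa20}
A.~Lenz, P.~H. Siegel, A.~Wachter-Zeh, and E.~Yaakobi, ``Coding over
sets for DNA storage,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~4,
pp. 2331--2351, 2020.

\bibitem{Lev66}
V.~I. Levenshtein, ``Binary codes capable of correcting deletions,
insertions, and reversals,'' \emph{Soviet Physics Doklady}, vol.~10,
no.~8, pp. 707--710, 1966.

\bibitem{McD89}
C.~McDiarmid, ``On the method of bounded differences,'' in \emph{Surveys
in Combinatorics}. Cambridge Univ. Press, 1989, pp. 148--188.

\bibitem{Pik25}
O.~Pikhurko, ``Constructions of Tur\'an systems that are tight up to a
multiplicative constant,'' \emph{Adv. Math.}, vol. 464, 2025.

\bibitem{ShoHec21}
I.~Shomorony and R.~Heckel, ``DNA-based storage: Models and fundamental
limits,'' \emph{IEEE Trans. Inf. Theory}, vol.~67, no.~6,
pp. 3675--3689, 2021.

\bibitem{Sid24}
A.~Sidorenko, ``Tur\'an numbers of $r$-graphs on $r+1$ vertices,''
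\emph{J. Combin. Theory Ser. B}, vol. 169, pp. 150--160, 2024.

\bibitem{VarTen65}
R.~R. Varshamov and G.~M. Tenengolts, ``Codes which correct single
asymmetric errors,'' \emph{Avtomatika i Telemekhanika}, vol.~26, no.~2,
pp. 288--292, 1965.

\bibitem{YehSch20}
Y.~Yehezkeally and M.~Schwartz, ``Reconstruction codes for DNA sequences
with uniform tandem-duplication errors,'' \emph{IEEE Trans. Inf.
Theory}, vol.~66, no.~5, pp. 2658--2668, 2020.

\end{thebibliography}
\end{document}
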